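\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\iA}{\mathcal{A}}
\newcommand{\re}{\operatorname{Re}}

\title{A negative answer to the problem of Banach and Ulam on invariant
measures in compact metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two subsets of a metric space are \emph{congruent} if there is a distance
preserving bijection between them. In Problem 2 of the Scottish Book, Banach
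and Ulam asked whether every compact metric space carries a finitely additive
Borel probability measure that takes equal values on congruent sets.

We show that the answer is negative. There is a path connected compact subset
of $\RR^3$ that is paradoxical with Borel pieces, and there is a compact
ultrametric space that is paradoxical in the same sense. In these spaces one
cannot even give equal measure to congruent \emph{compact} sets, although by a
theorem of Mycielski this is always possible for congruent \emph{open} sets.
We also answer the second part of the problem: for some $n$, a compact metric
space can be partitioned both into $n$ and into $2n$ Borel sets, all congruent
to each other.
\end{abstract}

\noindent{\footnotesize MSC codes: Primary 28C10; Secondary 28A75, 39A70,
54E45.\\
Key words: Banach--Ulam problem, invariant measure, paradoxical decomposition.}

\section{Preliminaries}

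The isometry group of a compact metric space is compact, and so it preserves a
Borel probability measure. Congruences between subsets need not extend to the
whole space, and are much harder to respect. A convergent sequence with its
limit already shows that countable additivity has to be given up, since any
two singletons are congruent. In 1935 Banach and Ulam posed the following two
questions \cite[Problem 2]{SB}.

\begin{itemize}
\item[(a)] Does every non-empty compact metric space carry a finitely additive
probability measure on its Borel sets such that congruent sets have equal
measure?
\item[(b)] Can a non-empty compact metric space be partitioned into $n$ Borel
sets, and also into $m\ne n$ Borel sets, with all $n+m$ sets congruent?
\end{itemize}

Several positive results are known about (a). Mycielski \cite{My} proved that
there is always a Borel probability measure for which congruent open sets have
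equal measure. The answer to (a) is affirmative for countable spaces, by Davies
and Ostaszewski \cite{DO}, and for locally homogeneous spaces, by Bandt and
Baraki \cite{BB}. The classical paradoxes give no counterexample: the pieces in
the Banach--Tarski paradox cannot all be Borel, and the countable paradoxical
plane sets of Mazurkiewicz and Sierpi\'nski \cite{MS} and of Just \cite{Ju} are
not compact. See \cite{SB} and \cite{TW} for further background. As far as we
know, both questions have remained open. We answer (a) in the negative and (b)
in the affirmative.

\begin{notation}
We write $\chi_P$, $\overline P$ and $|P|$ for the characteristic function,
closure and cardinality of $P$, and $P\cong Q$ if $P$ and $Q$ are congruent. An
\emph{isometry} of a metric space $M$ is a distance preserving map of $M$ onto
itself. A \emph{copy} of $P\subset M$ is an image of $P$ under an isometry of
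$M$. For a finite set $B$, let $B^*$ be the set of finite words over $B$,
including the empty word $\emptyset$. The length of a word $w$ is $|w|$, and
$wb$ is $w$ followed by the letter $b$.
\end{notation}

\begin{definition}
Let $X$ be a compact metric space, and let $\iA(X)$ be the algebra generated by
its compact subsets. A \emph{content} on $X$ is a finitely additive function
$\mu:\iA(X)\to[0,\infty)$. It is \emph{invariant} if
\begin{equation}\label{system}
\mu(C)-\mu(C')=0\qquad (C,C'\subset X \text{ compact},\ C\cong C').
\end{equation}
\end{definition}

\begin{definition}\label{d:par}
A metric space $E$ is \emph{Borel paradoxical} if there are a partition of $E$
into Borel sets $P_1,\dots,P_n$, Borel sets $P_i'\cong P_i$, and an $l<n$ such
that both $P'_1,\dots,P'_l$ and $P'_{l+1},\dots,P'_n$ are partitions of $E$.
\end{definition}

A non-empty compact space is a counterexample to (a) if it has no non-zero
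invariant content, and also if it is Borel paradoxical. Our spaces will have
both properties. For the second one we use some standard bookkeeping.

\begin{definition}
For Borel sets $P,Q\subset M$ and positive integers $k,l$, put
$kP=P\times\{1,\dots,k\}$, and identify $1P$ with $P$. We write $kP\preceq lQ$
if there are an injection $kP\to lQ$ and a finite Borel partition of $kP$ on
each piece of which the injection has the form $(x,j)\mapsto(gx,j')$, with
fixed $j,j'$ and a fixed isometry $g$ of $M$.
\end{definition}

This relation is transitive, and $kP\preceq lQ$ and $k'P\preceq l'Q$ imply
$(k+k')P\preceq(l+l')Q$.

\begin{fact}\label{f:count}
Let $C_1,\dots,C_n\subset M$ be Borel and let $g_1,\dots,g_n$ be isometries. If
$\sum_i\chi_{C_i}\ge k\chi_P$ and $\sum_i\chi_{g_iC_i}\le l\chi_Q$, then
$kP\preceq lQ$.
\end{fact}

\begin{proof}
Given $(x,j)\in kP$, let $i$ be the $j$th index with $x\in C_i$. Let $j'$ be
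the number of indices $i'\le i$ with $g_ix\in g_{i'}C_{i'}$, and send $(x,j)$
to $(g_ix,j')\in lQ$. This image determines $i$, and hence $x$ and $j$. The
sets on which $(j,i,j')$ is constant are Borel.
\end{proof}

\begin{fact}\label{f:sb}
If $E\subset M$ is Borel and $2E\preceq E$, then $E$ is Borel paradoxical.
\end{fact}

\begin{proof}
This is Banach's form of the Schr\"oder--Bernstein argument. Let
$\varphi:2E\to E$ be the given injection, let $\iota(x)=(x,1)$, and consider
the Borel set $R=\bigcup_{n\ge0}(\iota\varphi)^n(E\times\{2\})$. The map equal
to $\varphi$ on $R$ and to $\iota^{-1}$ elsewhere is a bijection of $2E$ onto
$E$, and it is given by isometries on finitely many Borel pieces.
\end{proof}

Our approach has parallels in the work of Elekes and Laczkovich \cite{EL} on infinite
systems of difference equations. They test solvability under a bound by means
of the equations that can be \emph{deduced} from finitely many members of the
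system, using the Hahn--Banach theorem \cite[Definition 3.1, Theorem 3.2]{EL}.
They also build unsolvable systems by moving subsets of perfect sets with
independent translations, so that the images do not overlap
\cite[Lemma 6.1, Theorem 6.2]{EL}. We state a similar test for (\ref{system}), in their terminology.
Independent isometries produce a tree of compact sets with bounded overlap, and
the equations force its union to have measure zero. The difficulty is that the
measure may sit on the set of limit points of the tree. The new step is to make
the sets shrink along the tree, using only finitely many isometries, so that
\emph{the limit set is covered by finitely many copies of the root}.

The use of the maps $z\mapsto\alpha z+b$ with transcendental $\alpha$ goes back
to \cite{MS}, and the idea of choosing $b$ so that the orbit stays bounded is
from \cite{Ju}. Lemma \ref{l:thin} is related to Katznelson's thin
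$\alpha\beta$-sets \cite{Ka}, and to the discovery of Boshernitzan and Kornfeld
\cite{BK} that a piecewise translation can compress an interval to a Cantor set.

Section \ref{s:arb} contains the general criterion. In Section \ref{s:ultra} we
apply it to a short $2$-adic example, which settles both questions; see Theorem
\ref{t:ultra} and Corollary \ref{c:b}. The example in $\RR^3$ is Theorem
\ref{t:R3} of Section \ref{s:R3}.

\section{Arbitrary compact spaces}\label{s:arb}

\begin{definition}
A function on a compact metric space $X$ is \emph{deducible} if it is a finite
real linear combination of differences $\chi_C-\chi_{C'}$, where $C$ and $C'$
are congruent compact subsets of $X$. We write $f\lesssim f'$ if $f\le f'+h$ on
$X$ for some deducible $h$.
\end{definition}

The relation $\lesssim$ is transitive, and is preserved by sums and by
multiplication by positive constants. The next statement is the counterpart of
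\cite[Theorem 3.2]{EL}, and a version of Tarski's duality between measures and
paradoxes (see \cite{TW}). The examples need only its easy implication. The
converse shows that nothing is lost by looking for a finite deduction.

\begin{theorem}\label{t:HB}
A non-empty compact metric space $X$ has a non-zero invariant content if and
only if no deducible function is positive everywhere on $X$.
\end{theorem}

\begin{proof}
A deducible function has integral zero with respect to every invariant content.
It takes finitely many values, so if it is positive everywhere, then every
invariant content vanishes.

If there is no such function, then $\max h\ge0$ for every deducible $h$. By the
Hahn--Banach theorem, the zero functional on the deducible functions extends to
a linear functional $L$ on the $\iA(X)$-measurable simple functions with
$L(f)\le\max f$. Then also $L(f)\ge\min f$. Thus $\mu(P)=L(\chi_P)$ is an
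invariant content with $\mu(X)=1$.
\end{proof}

Both examples will be obtained from the following criterion.

\begin{theorem}\label{t:tree}
Let $M$ be a metric space, let $B$ and $T$ be finite sets, and let $g_{b,t}$
$(b\in B,\ t\in T)$ be isometries of $M$. Let $s$ and $N$ be positive integers
with $N>q:=s|T|$. Suppose that $Z$ and $H_w$ $(w\in B^*)$ are compact subsets
of $M$, that $H_\emptyset$ is non-empty, and that
\begin{itemize}
\item[\rm(i)] every open set containing $Z$ contains $H_w$ for all but finitely
many $w$;
\item[\rm(ii)] every point belongs to $H_w$ for at most $s$ words $w$;
\item[\rm(iii)] for every $w$ and $x\in H_w$ there are at least $N$ pairs
$(b,t)$ with $g_{b,t}x\in H_{wb}$;
\item[\rm(iv)] $Z$ is covered by finitely many copies of $H_\emptyset$.
\end{itemize}
Then $X=Z\cup\bigcup_wH_w$ is compact and has no non-zero invariant content.

Moreover, let $E\subset M$ be a compact set that contains $q$ pairwise disjoint
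copies of $X$ and is covered by finitely many copies of $X$. Then $E$ is Borel
paradoxical and has no non-zero invariant content.
\end{theorem}

\begin{proof}
If $F_w\subset H_w$ are compact sets, then
\begin{equation}\label{cpt}
Z\cup\bigcup_wF_w\quad\text{is compact.}
\end{equation}
Indeed, finitely many members of any open cover suffice to cover $Z$, and by
(i) they cover all but finitely many $F_w$. In particular, $X$ is compact. Put
\[
Y=\bigcup_wH_w,\qquad C_{w,b,t}=H_w\cap g_{b,t}^{-1}H_{wb},\qquad
C_{b,t}=\bigcup_wC_{w,b,t}.
\]
We have
\begin{equation}\label{expand}
\sum_{b,t}\chi_{C_{b,t}}\ge N\chi_Y,\qquad
\sum_{b,t}\chi_{g_{b,t}C_{b,t}}\le q\chi_Y.
\end{equation}
The first inequality follows from (iii). For the second, note that if
$x\in g_{b,t}C_{b,t}$, then $x\in H_{wb}$ for some $w$. By (ii), this leaves at
most $s$ possibilities for $b$.

We begin by showing that the limit set is negligible, in the sense that on $X$
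\begin{equation}\label{small}
\chi_Z\lesssim\varepsilon\qquad\text{for every constant }\varepsilon>0.
\end{equation}
By (iii), for every word $w$,
\[
N\chi_{H_w}\le\sum_{b,t}\chi_{C_{w,b,t}}
\lesssim\sum_{b,t}\chi_{g_{b,t}C_{w,b,t}}\le|T|\sum_b\chi_{H_{wb}}.
\]
Hence the functions $f_n=\sum_{|w|=n}\chi_{H_w}$ satisfy
$f_n\lesssim(|T|/N)f_{n+1}$. Since $f_n\le s$, we get
$\chi_{H_\emptyset}\lesssim s(|T|/N)^n$ for every $n$. By (iv), $Z$ is the
union of finitely many, say $l$, compact sets congruent to compact subsets of
$H_\emptyset$. So $\chi_Z\lesssim l\chi_{H_\emptyset}$, and (\ref{small})
follows from $|T|<N$.

Next let $F_{b,t}=\overline{C_{b,t}}$. Two applications of (\ref{cpt}) give
\[
F_{b,t}\subset C_{b,t}\cup Z,\qquad
g_{b,t}F_{b,t}=\overline{g_{b,t}C_{b,t}}\subset g_{b,t}C_{b,t}\cup Z.
\]
Thus $F_{b,t}$ and $g_{b,t}F_{b,t}$ are congruent compact subsets of $X$. Using
(\ref{expand}) and (\ref{small}), we obtain on $X$
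\begin{align*}
N&\le\sum_{b,t}\chi_{F_{b,t}}+N\chi_Z
\lesssim\sum_{b,t}\chi_{g_{b,t}F_{b,t}}+N\chi_Z\\
&\le q+\bigl(|B||T|+N\bigr)\chi_Z\lesssim q+\tfrac12 .
\end{align*}
As $N\ge q+1$, some deducible function is at least $1/2$ everywhere. By Theorem
\ref{t:HB}, every invariant content on $X$ is zero.

Now let $\mu$ be an invariant content on $E$, and let $X'\subset E$ be a copy
of $X$. By what we have proved, $\mu(X')=0$. Since $E$ is a finite union of
compact sets congruent to subsets of $X'$, we get $\mu(E)=0$.

Finally, (\ref{expand}) and Fact \ref{f:count} give $(q+1)Y\preceq qY$. Hence
$(k+1)Y\preceq kY$ for $k\ge q$, and so $kY\preceq qY$ for all $k$. By (iv),
the set $X$, and therefore $E$, is covered by finitely many copies of $Y$. By
Fact \ref{f:count}, $E\preceq kY$ for some $k$. Since $E$ contains $q$ disjoint
copies of $Y$,
\[
2E\preceq(2k)Y\preceq qY\preceq E,
\]
and Fact \ref{f:sb} applies.
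\end{proof}

Condition (iii) prevents the sets $H_w$ from shrinking quickly, while (i) and
(iv) ask for a small limit. The following notion reconciles these requirements.

\begin{definition}
Let $G$ be a metrizable abelian group, and let $T\subset G$ be a finite set
with $0\in T=-T$. A \emph{$T$-walk} is a finite sequence whose consecutive
differences belong to $T$. A \emph{$T$-funnel} is a sequence
$K_0\supset K_1\supset\cdots$ of non-empty compact sets such that
$K_n\subset K_{n+1}+T$ for every $n$.
\end{definition}

\begin{lemma}\label{l:funnel}
Let $U_0\supset U_1\supset\cdots$ be non-empty compact subsets of $G$. Suppose
that for every $k$ there is an integer $L_k\ge1$ such that each point of $U_k$
is joined to a point of $U_{k+1}$ by a $T$-walk in $U_k$ with at most $L_k$
steps. Then there is a $T$-funnel with $K_0=U_0$ and
$\bigcap_nK_n=\bigcap_kU_k$.
\end{lemma}

\begin{proof}
Put $U_{k,0}=U_{k+1}$ and $U_{k,i+1}=U_k\cap(U_{k,i}+T)$. These sets are
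compact and increase with $i$, and $U_{k,L_k}=U_k$ by assumption. The required
funnel is
\[
U_{0,L_0},\dots,U_{0,1},\ U_{1,L_1},\dots,U_{1,1},\ U_{2,L_2},\dots .\qedhere
\]
\end{proof}

\section{Ultrametric spaces}\label{s:ultra}

Let $\QQ_2$ be the field of $2$-adic numbers and $\ZZ_2$ its compact subring of
integers. We give $\QQ_2^3$ the maximum metric, which is an ultrametric.

\begin{theorem}\label{t:ultra}
There is a non-empty compact set $E\subset\QQ_2^3$ that is Borel paradoxical
and has no non-zero invariant content.
\end{theorem}

\begin{proof}
In the group $\QQ_2^2$ let $T=\{(0,0),(\pm1,0),(0,\pm1)\}$ and
\[
U_k=(2^k\ZZ_2\times\ZZ_2)\cup(\ZZ_2\times2^k\ZZ_2).
\]
Given a point of $U_k$, keep fixed a coordinate divisible by $2^k$, and add $1$
repeatedly to the other one. This walk stays in $U_k$ and reaches $U_{k+1}$
within $2^{k+1}$ steps. Lemma \ref{l:funnel} provides a $T$-funnel with
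$K_0=\ZZ_2^2$ whose intersection is
$A=(\{0\}\times\ZZ_2)\cup(\ZZ_2\times\{0\})$.

Let $B=\{0,1,\dots,6\}$, and define integers $z_w$ by $z_\emptyset=1$ and
$z_{wb}=7z_w+b$. They are distinct, as the base $7$ expansion of $z_w$ is the
digit $1$ followed by $w$. In $M=\QQ_2\times\QQ_2^2$ put
\[
g_{b,t}(z,y)=(7z+b,\,y+t),\qquad H_w=\{z_w\}\times K_{|w|},\qquad
Z=\ZZ_2\times A.
\]
The maps $g_{b,t}$ are isometries because $7$ is a $2$-adic unit.

We check the conditions of Theorem \ref{t:tree} with $s=1$, $N=7$ and $q=5$.
The compact sets $\ZZ_2\times K_n$ decrease to $Z$ and contain $H_w$ whenever
$|w|\ge n$, which gives (i). The sets $H_w$ are pairwise disjoint, which gives
(ii). If $(z_w,y)\in H_w$, choose $t\in T$ with $y+t\in K_{|w|+1}$. Then
$g_{b,t}(z_w,y)\in H_{wb}$ for all seven letters $b$, so (iii) holds. Finally,
$Z$ is the union of two copies of $H_\emptyset=\{1\}\times\ZZ_2^2$, obtained by
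translating and permuting the coordinates. This is (iv).

We may therefore take for $E$ the union of five disjoint translates of $X$.
\end{proof}

This answers (a). The answer to (b) follows by placing the pieces far apart.

\begin{corollary}\label{c:b}
There are a non-empty compact ultrametric space $E^*$, a Borel set
$Q\subset E^*$ and a positive integer $n$ such that $E^*$ can be partitioned
into $n$ Borel sets congruent to $Q$, and also into $2n$ Borel sets congruent
to $Q$.
\end{corollary}

\begin{proof}
Take $E$ from Theorem \ref{t:ultra}, and $P_i,P'_i,l,n$ as in Definition
\ref{d:par}. Let $E^*=E\times(\ZZ/2n\ZZ)$. Each layer carries the metric of
$E$, and points in different layers are at a fixed distance greater than the
diameter of $E$. This is a compact ultrametric space. The $2n$ cyclic shifts of
$Q=\bigcup_{i=1}^nP_i\times\{i\}$ form a partition of $E^*$.

Put $e_i=0$ for $i\le l$ and $e_i=1$ for $i>l$, and let
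\[
Q_j=\bigcup_{i=1}^nP'_i\times\{2(i+j)+e_i\}\qquad(j=1,\dots,n).
\]
The $n$ parts of $Q_j$ lie in different layers, so $Q_j\cong Q$. As $j$ varies,
every even layer receives each of $P'_1,\dots,P'_l$ exactly once, and every odd
layer receives each of $P'_{l+1},\dots,P'_n$ exactly once. Hence
$Q_1,\dots,Q_n$ also form a partition of $E^*$.
\end{proof}

\begin{remark}
No bound on the dimension of the space can restore a positive answer to (a).
Replace each non-zero distance $d$ in the set $E$ of Theorem \ref{t:ultra} by
$e^{-1/d}$. We obtain an ultrametric with the same topology and the same
congruences. In it, $E$ is covered by $O(\log^3(1/\varepsilon))$ balls of
radius $\varepsilon$, so its box dimension is zero.
\end{remark}

\section{Subsets of Euclidean space}\label{s:R3}

In $\RR^3=\CC\times\RR$ the branching will take place in the first factor and
the shrinking in the second. The sets $H_w$ will now intersect. To bound their
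overlap we use a funnel with a very thin intersection.

\begin{lemma}\label{l:thin}
There are a set $T\subset\RR$ with $0\in T=-T$ and $|T|=13$, and a $T$-funnel
with $K_0=[0,3]$, whose intersection $A$ has the following property. For all
$c_1,c_2,c_3\in\RR$ the set
\[
\{c_1a_1+c_2a_2+c_3a_3: a_1,a_2,a_3\in A\}
\]
has Lebesgue measure zero.
\end{lemma}

\begin{proof}
Let $\theta\in(0,1/2)$ satisfy $\theta^6+2\theta=1$, and put
$T=\{0\}\cup\{\pm\theta^j:0\le j\le5\}$. Define $V_k=\{0,\theta^k\}$ for
$0\le k\le5$, and
\begin{equation}\label{rec}
V_{k+6}=V_k\cup\bigl(V_{k+1}+\theta^k-\theta^{k+1}\bigr)
\cup\bigl(V_{k+1}+\theta^k-2\theta^{k+1}\bigr)\qquad(k\ge0).
\end{equation}
By induction, $V_k$ contains $0$ and $\theta^k$, and any two of its points are
joined by a $T$-walk in $V_k$. Indeed, the first two sets on the right of
(\ref{rec}) share the point $\theta^k$, the last two share
$\theta^k-\theta^{k+1}$, and the last contains
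$\theta^k-2\theta^{k+1}=\theta^{k+6}$. Induction also gives
$|V_k|\le2\cdot3^{k/5}$. Put
\[
W_k=\bigcup_{j=0}^{k+5}V_j,\qquad U_k=W_k+[0,2\theta^k].
\]
Then $|W_k|=O(3^{k/5})$ and $U_0=[0,3]$. By (\ref{rec}) we have
$W_{k+1}\subset W_k+[0,\theta^k]$. Since $2\theta<1$, it follows that
$U_{k+1}\subset U_k$.

Let $x=v+y$, where $v\in W_k$ and $y\in[0,2\theta^k]$. There is a $T$-walk from
$v$ to $0$ in $W_k$ with at most $|W_k|$ steps. Its translate by $y$ leads from
$x$ to $y$ in $U_k$. If $y\ge\theta^{k+1}$, the same argument with
$v=\theta^{k+1}\in W_k$ leads from $y$ to $y-\theta^{k+1}$ in $U_k$. After at
most $2/\theta$ such repetitions we arrive in $[0,\theta^{k+1})\subset
U_{k+1}$. So Lemma \ref{l:funnel} gives a $T$-funnel with $K_0=[0,3]$ and
intersection $A=\bigcap_kU_k$.

For each $k$, the set in the statement is covered by $|W_k|^3$ intervals of
length $2\theta^k(|c_1|+|c_2|+|c_3|)$. Their total length is
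$O((3^{3/5}/2)^k)$, which tends to zero because $3^3<2^5$.
\end{proof}

Fix $T$, $K_n$ and $A$ as in the lemma. Let $\alpha$ be a transcendental number
with $|\alpha|=1$, and let $B$ be the set of Gaussian integers of absolute
value at most $15$. Define isometries $\gamma_w$ $(w\in B^*)$ of $\CC$ by
\[
\gamma_\emptyset(z)=z,\qquad\gamma_{wb}(z)=\alpha\gamma_w(z)+b.
\]

\begin{lemma}\label{l:lines}
There are $\eta\in\CC$ with $|\eta|=1$ and $r\in[0,1]$ such that, with
\[
\Lambda=\{z\in\CC:\re(\eta z)\in r+A\},
\]
every point of $\CC$ belongs to $\gamma_w\Lambda$ for at most two words $w$.
\end{lemma}

\begin{proof}
For $w=b_1\dots b_n$ put $\sigma_w=\sum_{j=1}^nb_j\alpha^{-j}$. Then
$\gamma_w^{-1}(z)=\alpha^{-n}z-\sigma_w$, and so
\begin{equation}\label{member}
z\in\gamma_w\Lambda\iff
\re(\eta\alpha^{-|w|}z)\in r+\re(\eta\sigma_w)+A.
\end{equation}

Let $w\ne w'$ have the same length. Then $\sigma_w\ne\sigma_{w'}$, since
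$\alpha$ is transcendental over $\QQ(i)$. If $\gamma_w\Lambda$ meets
$\gamma_{w'}\Lambda$, then (\ref{member}) gives
$\re(\eta(\sigma_w-\sigma_{w'}))\in A-A$. The set $A-A$ is null by Lemma
\ref{l:thin}, so this holds only for a null set of points $\eta$ of the unit
circle. As there are countably many pairs of words, we can fix $\eta$ so that,
for every $r$, distinct words of equal length give disjoint sets.

Now let $w_1,w_2,w_3$ have three different lengths. The points
$u_j=\eta\alpha^{-|w_j|}$ are distinct points of the unit circle, and hence are
not collinear. Therefore there are real numbers $c_j$ with $\sum_jc_j=1$ and
$\sum_jc_ju_j=0$. Suppose that $z$ lies in all three sets
$\gamma_{w_j}\Lambda$. By (\ref{member}), there are $a_j\in A$ such that
\[
0=\sum_{j=1}^3c_j\re(u_jz)
=r+\sum_{j=1}^3c_j\re(\eta\sigma_{w_j})+\sum_{j=1}^3c_ja_j.
\]
By Lemma \ref{l:thin}, this confines $r$ to a null set. It remains to choose
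$r\in[0,1]$ outside the countably many null sets obtained in this way.
\end{proof}

\begin{theorem}\label{t:R3}
There is a non-empty, path connected compact set $E\subset\RR^3$ that is Borel
paradoxical and has no non-zero invariant content.
\end{theorem}

\begin{proof}
Let $D\subset\CC$ be the square $[-5,5]^2$, and take $\eta$, $r$ and $\Lambda$
from Lemma \ref{l:lines}. In the Euclidean space $M=\CC\times\RR$ put
\[
g_{b,t}(z,y)=(\alpha z+b,\,y+t),\qquad
H_w=(D\cap\gamma_w\Lambda)\times K_{|w|},\qquad Z=D\times A.
\]
We verify the conditions of Theorem \ref{t:tree} with $s=2$, $N=100$ and
$q=26$.

The compact sets $D\times K_n$ decrease to $Z$ and contain $H_w$ whenever
$|w|\ge n$, so (i) holds. Condition (ii) follows from Lemma \ref{l:lines}.

Let $(z,y)\in H_w$, and choose $t\in T$ with $y+t\in K_{|w|+1}$. The square
$D-\alpha z$ contains at least $100$ Gaussian integers $b$. Each of them
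satisfies $|b|\le10\sqrt2<15$, and so belongs to $B$. For these $b$ we have
$\alpha z+b\in D\cap\gamma_{wb}\Lambda$, that is, $g_{b,t}(z,y)\in H_{wb}$.
This proves (iii).

If $a\in A$ and $v\in[0,3]$, then $|r+a+iv|\le5$. Hence $H_\emptyset$ contains
the set
\[
\{(\overline\eta(r+a+iv),\,y):a\in A,\ v,y\in[0,3]\},
\]
which is a copy of $[0,3]^2\times A$. In particular, $H_\emptyset$ is
non-empty. Sixteen translates of $[0,3]^2\times A$ cover $Z$, so (iv) holds.

Let $X\subset D\times[0,3]$ be the resulting compact set, and put
\[
E=\bigl(\partial D\times[0,103]\bigr)\cup\bigcup_{j=0}^{25}\bigl(X+(0,4j)\bigr).
\]
The $26$ translates of $X$ are pairwise disjoint. The wall
$\partial D\times[0,103]$ is covered by finitely many squares of side $3$, each
of which lies in a copy of $H_\emptyset\subset X$. By Theorem \ref{t:tree}, $E$
is Borel paradoxical and has no non-zero invariant content.

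Each $\gamma_w\Lambda$ is a union of lines. So every point of $E$ is joined to
the wall by a horizontal segment contained in $E$. Since the wall is path
connected, so is $E$.
\end{proof}

\begin{remark}
Congruences between subsets of a Euclidean space extend to isometries of the
space. The isometry group of $\RR$ is supramenable: every non-empty subset of
$\RR$ has measure $1$ for some invariant, finitely additive, $[0,\infty]$-valued
measure defined on all subsets (see \cite{TW}). Thus Theorem \ref{t:R3} has no
analogue on the line, and the plane is the only Euclidean case that we leave
undecided.
\end{remark}

\begin{question}
Is there a non-empty Borel paradoxical compact subset of $\RR^2$?
\end{question}

\begin{question}
For which pairs $(n,m)$ is the answer to {\rm(b)} affirmative? Is $(2,3)$ such
a pair?
\end{question}

\end{document}
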